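\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\OO}{{\mathcal O}}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\St}{St}

\begin{document}

\title{The Noether--Lefschetz problem for nodal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{The ground field is $\CC$.}

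\begin{abstract}
We prove that the Severi variety of surfaces of degree $d$ in $\PP^3$ with $\delta$ nodes is irreducible, and that its very general member has class group $\ZZ$, provided that $\delta\le\frac25d^2-cd^{7/4}$ for an absolute constant $c$. The coefficient $\frac25$ is optimal for both assertions. Namely, for all large $d$ and some $\delta\le\frac25d^2+O(d^{3/2})$, the Severi variety has a component all of whose members have class group of rank at least $2$.
\end{abstract}

\maketitle

\section{Introduction}
\label{section:introduction}

Let $X\subset\PP^3$ be a nodal surface of degree $d\ge4$, so that all singularities of $X$ are ordinary double points. We call $X$ \emph{factorial} if its homogeneous coordinate ring is a UFD. Equivalently, the group $\Cl(X)$ is generated by a plane section, or every curve on $X$ is cut out by another surface.

Let $\V_{d,\delta}$ be the Severi variety of nodal surfaces of degree $d$ with exactly $\delta$ nodes. The Noether--Lefschetz theorem says that a very general\footnote{That is, outside a countable union of proper closed subsets.} member of $\V_{d,0}$ is factorial. The Noether--Lefschetz problem for nodal surfaces asks for which $\delta$ the same is true on every irreducible component of $\V_{d,\delta}$. Surfaces with nodes at general points are covered by the following special case of the main theorem of \cite{RaSr09} (see also \cite{BrNo11}).

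\begin{theorem}
\label{theorem:RS}
Let $Y$ be a smooth projective threefold, and let $L$ be a very ample divisor such that $K_Y+L$ is globally generated. Then the restriction $\Pic(Y)\to\Pic(S)$ is an isomorphism for a very general $S\in|L|$.
\end{theorem}

The difficulty is that the nodes may be in special position along a whole component of $\V_{d,\delta}$. Our main result has no assumption on their position.

\begin{theorem}
\label{theorem:main}
There is an absolute constant $c$ with the following property. If
$$
1\le\delta\le\frac25d^2-cd^{7/4},
$$
then a very general member of every component of $\V_{d,\delta}$ is factorial.
\end{theorem}

We deduce it from the solution of the Severi problem in the same range.

\begin{theorem}
\label{theorem:Severi}
Under the assumptions of Theorem~\ref{theorem:main}, the variety $\V_{d,\delta}$ is irreducible of codimension $\delta$, and the nodes of its general member are $\delta$ general points of $\PP^3$.
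\end{theorem}

The coefficient $\frac25$ comes from the following surfaces, whose deformations were discussed by Kloosterman in \cite{Kl17}.

\begin{example}
\label{example:plane}
Let $1\le a<d/2$, and let $X$ be given by
$$
x\,Q(x,y,z,w)+G(y,z,w)^2\,B(y,z,w)=0,
$$
where $Q$, $G$ and $B$ are general forms of degrees $d-1$, $a$ and $d-2a$. Then $X$ is nodal with $a(d-1)$ nodes, and these surfaces form a family of codimension
$$
a(d-1)-\frac a2(5a-2d-5)
$$
(see Lemma~\ref{lemma:example}). This is less than the number of nodes as soon as $a>\frac25d+1$.
\end{example}

The surfaces in Example~\ref{example:plane} are not factorial, but a priori they could be limits of factorial surfaces with the same number of nodes. We prove that the Noether--Lefschetz theorem does fail on an entire component.

\begin{theorem}
\label{theorem:sharp}
There is an absolute constant $c'$ such that for every sufficiently large $d$ there are a number $\delta\le\frac25d^2+c'd^{3/2}$ and a component $V$ of $\V_{d,\delta}$ with the following properties:
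\begin{itemize}
\item the codimension of $V$ is less than $\delta$, and $\V_{d,\delta}$ is reducible;
\item the group $\Cl(X)$ has rank at least $2$ for every $X\in V$.
\end{itemize}
\end{theorem}

\begin{corollary}
\label{corollary:limit}
Let $\nu(d)$ be the least $\delta$ such that some component of $\V_{d,\delta}$ has no factorial member, and let $\iota(d)$ be the least $\delta$ such that $\V_{d,\delta}$ is reducible. Then
$$
\lim_{d\to\infty}\frac{\nu(d)}{d^2}=\lim_{d\to\infty}\frac{\iota(d)}{d^2}=\frac25.
$$
\end{corollary}

The varieties $\V_{d,\delta}$ go back to Severi \cite{Se46}. Irreducible plane curves of given degree with a given number of nodes form an irreducible family of the expected dimension (see \cite{Ha86}). For surfaces, B.~Segre found families of larger than expected dimension (see \cite{Seg47}). Recent work on nodal surfaces and their degenerations includes \cite{CiGa26} and \cite{Kl26}.

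\begin{remark}
\label{remark:known}
The variety $\V_{d,\delta}$ is smooth of codimension $\delta$ if $d\le7$ by \cite{Di17}, and if $\delta\le4d-5$ by \cite{Kl17}. To my knowledge, the published bounds that apply to all components for large $d$ are linear in $d$. For $d\ge8$ there are surfaces with $4d-4$ nodes at which the equisingular tangent space is too large (see \cite{Kl17}). Thus Theorem~\ref{theorem:Severi} cannot be obtained by proving that the nodes of every member impose independent conditions on forms of degree $d$.
\end{remark}

The proofs rest on one estimate, Proposition~\ref{proposition:estimate}. If no node of $X$ can be separated from the others by a form of degree about $d/2$, then all nodes lie on a surface of degree $O(\sqrt{\delta/d})$. Keeping the nodes on such a surface costs extra conditions, and the only possible saving comes from a curve along which this surface touches $X$. A contact curve of degree $k$ carries about $kd$ nodes and costs at least about $2kd-\frac52k^2$ conditions. So there is no saving until $k$ reaches $\frac25d$.

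We determine the two thresholds only asymptotically, and we do not compute $c$ and $c'$. Example~\ref{example:plane} and Lemma~\ref{lemma:principal} give $\iota(d)\le\frac25d^2+O(d)$. I expect the following, but do not prove it.

\begin{conjecture}
One has $\iota(d)=\frac25d^2+O(d)$.
\end{conjecture}

\section{The proof of Theorem~\ref{theorem:Severi}}
\label{section:Severi}

Let $R_j$ be the space of forms of degree $j$ on $\PP^3$. We use the same letter for an auxiliary surface and its equation, and we write $F$ for the equation of $X$. We regard $\V_{d,\delta}$ as a reduced locally closed cone in $R_d$, and codimensions of families are taken in $R_d$. For a closed subscheme $Z\subset\PP^3$, let $h_Z(j)$ be the codimension in $R_j$ of the space of forms vanishing on $Z$. This is a non-decreasing function of $j$.

Throughout, $d$ is larger than a suitable absolute constant, and $1\le\delta\le d^2$. All constants implied by $O(\cdot)$ are absolute. Put
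$$
m=\Big\lfloor\frac{d-1}2\Big\rfloor,\qquad \sigma=\sqrt{\delta/d}\le\sqrt d.
$$

\begin{remark}
\label{remark:local}
Let $F\in\V_{d,\delta}$ have nodes $p_1,\dots,p_\delta$, and choose an affine chart containing them. A form $F'$ close to $F$ has a unique critical point $p_i(F')$ close to $p_i$. This point is non-degenerate and depends holomorphically on $F'$. The critical value $\varphi_i(F')$ has differential $G\mapsto G(p_i)$ at $F$, and the surface $F'=0$ is smooth away from the points $p_i(F')$. Near $F$, the variety $\V_{d,\delta}$ is therefore given by $\varphi_1=\dots=\varphi_\delta=0$. In particular:
\begin{itemize}
\item every component of $\V_{d,\delta}$ has codimension at most $\delta$;
\item every tangent vector to $\V_{d,\delta}$ at $F$ is a form vanishing at the nodes.
\end{itemize}
\end{remark}

\begin{definition}
A node $p$ of $X$ is \emph{separated} if some form of degree $m$ vanishes at all other nodes of $X$ but not at $p$. Let $\V^\circ_{d,\delta}\subset\V_{d,\delta}$ be the open subset of surfaces all of whose nodes are separated, that is, whose nodes impose independent conditions on $R_m$.
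\end{definition}

\begin{lemma}
\label{lemma:principal}
The set $\V^\circ_{d,\delta}$ is non-empty and irreducible of codimension $\delta$. The nodes of its general member are general points of $\PP^3$.
\end{lemma}

\begin{proof}
Let $p_1,\dots,p_\delta$ be points imposing independent conditions on $R_m$, and let $B_i\in R_m$ vanish at all of them except $p_i$. Since $d-2m\ge1$, the forms in $B_i^2R_{d-2m}$ show that being singular at these points is $4\delta$ independent conditions on $R_d$. Hence the members of $\V^\circ_{d,\delta}$ with ordered nodes form an open subset of a vector bundle of rank $\dim R_d-4\delta$ over an open subset of $(\PP^3)^\delta$. It remains to see that this subset is non-empty.

Let $j=\lceil2d^{2/3}\rceil$. Then $\dim R_j\ge\delta$, and $2j+3\le d$. So $\delta$ general points impose independent conditions on $R_j$ and on $R_m$, and their ideal is generated in degrees at most $j+1$. Let $Y$ be the blow up of these points, let $E=\sum E_i$ be the exceptional divisor, and let $H$ be the pull back of a plane. Then $(j+1)H-E$ is free and $(j+2)H-E$ is very ample. Hence $dH-2E$ is very ample. A general member of $|dH-2E|$ is smooth and meets each plane $E_i$ in a smooth conic, so its image in $\PP^3$ belongs to $\V^\circ_{d,\delta}$.
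\end{proof}

\begin{lemma}
\label{lemma:removal}
Let $V\subset\V_{d,\delta}$ be an irreducible locally closed subset whose general member has a separated node. Then there is an irreducible locally closed subset $V'\subset\V_{d,\delta-1}$ with $\codim V'\le\codim V-1$, such that the set of nodes of each member of $V'$ is obtained from that of a member of $V$ by deleting a separated node.
\end{lemma}

\begin{proof}
Choose an irreducible variety $W$ of dimension $\dim V$ consisting of tuples $(F,p_1,\dots,p_\delta)$, where $F\in V$, the $p_i$ are its nodes, and $p_\delta$ is separated. Let $Z$ be the set of the corresponding tuples $z=(p_1,\dots,p_{\delta-1})$. After shrinking $W$, we may assume that $Z$ is locally closed and that the spaces of forms of degree $d$ singular at $z$ make up a vector bundle $\mathcal E$ over $Z$.

Let $\mathcal E^\circ\subset\mathcal E$ be the open subset of nodal surfaces with no further singular points. It is non-empty. Indeed, let $B\in R_m$ separate $p_\delta$, and take $L\in R_{d-2m}$ with $L(p_\delta)\ne0$. By Remark~\ref{remark:local}, the form $F+tB^2L$ lies in $\mathcal E^\circ$ for small $t\ne0$.

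The map $W\to\mathcal E$ has finite fibres and misses $\mathcal E^\circ$, so $\dim\mathcal E^\circ\ge\dim V+1$. The map $\mathcal E^\circ\to\V_{d,\delta-1}$ also has finite fibres. Take for $V'$ a dense locally closed subset of its image.
\end{proof}

We now study surfaces without separated nodes. We need two known results. The first is the linear Kneser theorem of Mirandola and Z\'emor \cite{MiZe15}. For a subspace $U$ of the algebra $\CC^n$, put $\St(U)=\{f\in\CC^n: fU\subset U\}$.

\begin{theorem}
\label{theorem:Kneser}
Let $U,U'\subset\CC^n$ be subspaces containing $1$, and let $UU'$ be the span of the products of their elements. Then
$$
\dim UU'\ge\dim U+\dim U'-\dim\St(UU').
$$
\end{theorem}

The second is due to Waldschmidt and Skoda (see \cite{Wa77}, \cite{Sk77}).

\begin{theorem}
\label{theorem:WS}
If a surface of degree $s$ has multiplicity at least $M$ at every point of a non-empty finite subset of $\PP^3$, then this subset lies on a surface of degree at most $3s/M$.
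\end{theorem}

Theorem~\ref{theorem:Kneser} was applied to Hilbert functions of Cayley--Bacharach sets in \cite{End26}, and the first half of the next proof uses it in the same way.

\begin{lemma}
\label{lemma:surfaces}
Suppose that $X\in\V_{d,\delta}$ has no separated node. Put $s=\lceil7\sigma\rceil$. Then $\sigma^2\ge\frac12$ and $s\le9\sigma$, and there are reduced surfaces $S_1$ and $S_2$ of degree at most $s$ such that
\begin{itemize}
\item at least $\delta/(36\sqrt\sigma)$ nodes of $X$ are smooth points of $S_1$;
\item all nodes of $X$ lie on $S_2$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\Sigma=\Sing(X)$. Choose an affine chart containing $\Sigma$, and let $U_j\subset\CC^\Sigma$ be the image of $R_j$. Then $\dim U_j=h_\Sigma(j)$ and $U_iU_j=U_{i+j}$. In particular, $\St(U_j)\subset\St(U_m)$ for $j\le m$.

The subalgebra $\St(U_m)\subset\CC^\Sigma$ is spanned by the characteristic functions of the blocks of a partition of $\Sigma$. Suppose that a block has at most $m+1$ points. A product of $m$ linear forms separates one of them from the rest of the block. Multiplying it by the characteristic function of the block, we get an element of $U_m$ supported at one point, so this node is separated. Hence each block has at least $m+2\ge d/2$ points. This gives $\sigma^2\ge\frac12$, so that $5\le s\le9\sigma$, and it gives $\dim\St(U_m)\le2\sigma^2$.

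Let $q=\lfloor m/s\rfloor$, so that $q\ge d/(6s)$. Repeated use of Theorem~\ref{theorem:Kneser} yields
$$
\delta\ge h_\Sigma(qs)\ge q\big(h_\Sigma(s)-2\sigma^2\big).
$$
Therefore $h_\Sigma(s)\le8s\sigma^2<s^3/6<\dim R_s$. So $\Sigma$ lies on a reduced surface $S_2$ of degree at most $s$.

Let $M=\lceil\sqrt s\,\rceil$. Then $3\le M\le6\sqrt\sigma$. We claim that some surface $B$ of degree at most $s$ has multiplicity between $1$ and $3M$ at no fewer than $\delta/2$ nodes. If $S_2$ has multiplicity at most $M$ at no fewer than $\delta/2$ nodes, take $B=S_2$. Otherwise Theorem~\ref{theorem:WS} provides a surface $B$ through at least $\delta/2$ nodes whose degree is at most $3s/M\le\min(s,3M)$.

Thus $B$ has one and the same multiplicity $\mu\ge1$ at no fewer than $\delta/(6M)$ nodes. The $(\mu-1)$-st derivative of $B$ in a general direction has multiplicity exactly $1$ at these nodes. Let $S_1$ be its reduced zero locus.
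\end{proof}

\begin{definition}
Let $S$ be a reduced surface of degree less than $d$. The \emph{contact curve} of $X$ and $S$ is the reduced union of those components of $X\cap S$ that are not contained in $\Sing(S)$ and along which the scheme $X\cap S$ is non-reduced. It may be empty. If $D$ is a union of its components, then $2D$ denotes the scheme-theoretic closure of the divisor $2D$ on the smooth locus of $S$.
\end{definition}

The scheme $2D$ has degree $2\deg D$, has no embedded points, and lies in $X\cap S$. By a polar of a surface we mean a linear combination of the partial derivatives of its equation. The first assertion of the next lemma is the analogue of a bound that Cheltsov used to prove factoriality of nodal threefolds (see \cite{Ch06} for lines and conics on quartics, and \cite{Ch05}).

\begin{lemma}
\label{lemma:contact}
A reduced curve of degree $k$ contains at most $k(d-1)$ nodes of $X$. If $S$ is a reduced surface of degree $t<d$, then the contact curve of $X$ and $S$ has degree at most $\delta/(d-t)$.
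\end{lemma}

\begin{proof}
The polars of $X$ have degree $d-1$, and their base locus is the finite set $\Sing(X)$. The first assertion follows by intersecting the curve with a general polar.

Let $D$ be the contact curve. At a general point of each of its components, the surfaces $X$ and $S$ are smooth and tangent. So on the normalization of $D$ we have $\nabla F=\theta\,\nabla S$, where $\theta$ is a rational section of $\OO(d-t)$ that is non-zero on each component. Thus $\theta$ has at least $(d-t)\deg D$ zeros, counted with multiplicity, and all of them lie over nodes of $X$.

Let $p\in D$ be a node. The entries of $\nabla F$ generate the maximal ideal of $p$. If $S$ is singular at $p$, then the entries of $\nabla S$ belong to this ideal, so $\theta$ has no zero over $p$. If $S$ is smooth at $p$, then $F|_S$ has multiplicity exactly $2$ at $p$, since a non-degenerate quadratic form in three variables does not vanish on a plane. Then $D$ is smooth at $p$, and $\theta$ has a simple zero there. Hence $(d-t)\deg D\le\delta$.
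\end{proof}

We recall three standard facts. The first is a form of Castelnuovo's residual sequence, and the last is a weak form of Macaulay's growth bound. For a subspace $T\subset R_j$ and a non-zero form $P$ of degree $t\le j$, put $T:P=\{B\in R_{j-t}: PB\in T\}$.

\begin{lemma}
\label{lemma:standard}
Let $Z\subset\PP^3$ be a closed subscheme.
\begin{enumerate}
\item If $P$ and all forms in $T$ vanish on $Z$, then $\codim T\ge h_Z(j)+\codim(T:P)$.
\item If $Z$ is purely one-dimensional of degree $e$ without embedded points, then $h_Z(d)\ge ed-e^2/2$.
\item The ratio $h_Z(j)/\dim R_j$ is non-increasing in $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
The codimension of $T$ is the sum of the codimension of $T:P$ and the codimension of the image of $T$ in $R_j/PR_{j-t}$. This gives (1).

For a general plane $\Pi$, part (1) gives
$$
h_Z(i)-h_Z(i-1)\ge h_{Z\cap\Pi}(i)\ge\min(i+1,e).
$$
Summation over $0\le i\le d$ gives (2).

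For (3), replace the ideal of $Z$ by its initial ideal. Pick a monomial $\prod x_i^{a_i}$ of degree $j+1$ uniformly at random, and divide it by $x_i$ with probability $a_i/(j+1)$. The result is uniformly distributed among monomials of degree $j$. It lies outside the ideal whenever the original monomial does.
\end{proof}

The next result says that nodes on a surface of small degree are almost independent away from the contact curve. Its proof uses the classical independence of adjoint conditions.

\begin{proposition}
\label{proposition:conditions}
Let $S$ be a reduced surface of degree at most $s$, where $12s\le d$. Let $D$ be a union of components of the contact curve of $X$ and $S$, and put $k=\deg D$. Let $\Gamma$ be a set of nodes of $X$ that lie on $S$ but not on the contact curve. Then
$$
h_{2D\cup\Gamma}(d-2s)\ge\Big(1-\frac{12s}d\Big)\big(2kd-2k^2+|\Gamma|\big).
$$
\end{proposition}

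\begin{proof}
Put $t=\deg S$. Write $\Gamma=\Gamma'\sqcup\Gamma''$, where $S$ is smooth at the points of $\Gamma'$ and singular at the points of $\Gamma''$.

Consider first $\Gamma'$. The complete intersection $\Delta=X\cap S$ has dualizing sheaf $\omega_\Delta=\OO_\Delta(d+t-4)$, and the maps $R_j\to H^0(\OO_\Delta(j))$ are surjective. Let $C$ be the union of the components along which $\Delta$ is generically reduced, and let $\pi\colon\widetilde C\to C$ be its normalization. The trace map identifies $\pi_*\omega_{\widetilde C}$ with $\mathfrak c\otimes\omega_\Delta$ for an ideal sheaf $\mathfrak c\subset\OO_\Delta$.

The ideal $\mathfrak c$ is zero at the generic points of $D$. Near a point $p\in\Gamma'$, the curve $\Delta$ is reduced and $\mathfrak c$ is its conductor. Since $\Delta$ is singular at $p$, the point $p$ is an isolated point of the zero scheme of $\mathfrak c$. We have
$$
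H^1\big(\mathfrak c(d+t)\big)=H^1\big(\omega_{\widetilde C}(4)\big)=0,
$$
so $R_{d+t}$ surjects onto $H^0((\OO_\Delta/\mathfrak c)(d+t))$. Hence some form of degree $d+t$ vanishes on $2D$ and on $\Gamma'\setminus\{p\}$, but not at $p$. Together with Lemma~\ref{lemma:standard}(2), this gives
$$
h_{2D\cup\Gamma'}(d+t)=h_{2D}(d+t)+|\Gamma'|\ge2kd-2k^2+|\Gamma'|.
$$

Now let $P$ be a general polar of $S$. It vanishes on $\Gamma''$, has no common factor with $S$, and is not a zero divisor on $2D\cup\Gamma'$. Suppose that $\Gamma''\ne\varnothing$. Then $S$, $P$ and a general polar of $X$ cut out a finite complete intersection of type $(t,t-1,d-1)$ containing $\Gamma''$. Such a scheme imposes independent conditions on forms of degree at least $d+2t-5$. So in all cases $h_{\Gamma''}(d+2t-1)=|\Gamma''|$. By Lemma~\ref{lemma:standard}(1),
$$
h_{2D\cup\Gamma}(d+2t-1)\ge|\Gamma''|+h_{2D\cup\Gamma'}(d+t)\ge2kd-2k^2+|\Gamma|.
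$$
The same bound holds in degree $d+2s$. It remains to apply Lemma~\ref{lemma:standard}(3), because
$$
\frac{\dim R_{d-2s}}{\dim R_{d+2s}}\ge\Big(1-\frac{4s}d\Big)^3\ge1-\frac{12s}d.\qedhere
$$
\end{proof}

Eisenbud and Harris proved in \cite{EiHa92} that the Chow variety of effective one-cycles of degree $k\ge2$ in $\PP^3$ has dimension $\max\{4k,\,3+k(k+3)/2\}$. We use the following consequence, which also holds for $k\le1$.

\begin{theorem}
\label{theorem:Chow}
The Chow variety of curves of degree $k$ in $\PP^3$ has dimension at most $k^2/2+4k$.
\end{theorem}

Put
$$
g(k)=kd-\frac52k^2.
$$

\begin{proposition}
\label{proposition:estimate}
There is an absolute constant $C_0\ge1$ with the following property. Let $V\subset\V_{d,\delta}$ be an irreducible locally closed subset whose general member has no separated node. Then there are integers $k_1,k_2,\lambda\ge0$ such that
\begin{enumerate}
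\item $k_i\le\delta/d+18\sqrt d$, and if $k_i>0$ then a general member of $V$ contains a reduced curve of degree $k_i$;
\item $k_1d+\lambda\ge\delta/(36\sqrt\sigma)$;
\item $\codim V\ge\delta+g(k_1)+g(k_2)+\lambda-C_0\sigma^3$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a general $X\in V$, take $s$, $S_1$ and $S_2$ as in Lemma~\ref{lemma:surfaces}. We have $s\le9\sqrt d\le d/12$. Introduce the following notation:
\begin{itemize}
\item $D_1$ is the contact curve of $X$ and $S_1$;
\item $D_2$ is the union of those components of the contact curve of $X$ and $S_2$ that do not lie on $S_1$;
\item $\Gamma_1$ is the set of nodes in $S_1\setminus D_1$;
\item $\Gamma_2$ is the set of nodes outside $S_1\cup D_2$;
\item $\Lambda$ is the set of points of $\Gamma_1$ at which $S_1$ is smooth.
\end{itemize}
The double curve $2D_i$ is taken on $S_i$. Note that $\Gamma_2$ lies on $S_2$ and misses the whole contact curve of $X$ and $S_2$. Put $k_i=\deg D_i$ and $\lambda=|\Lambda|$.

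By Lemma~\ref{lemma:contact}, we have
$$
k_i\le\frac\delta{d-s}\le\min\Big(2\sigma^2,\ \frac\delta d+2s\Big),
$$
which gives the inequality in (1). A node at a smooth point of $S_1$ lies either on $D_1$ or in $\Lambda$, which gives (2). Every node lies in $\Gamma_1\cup\Gamma_2\cup D_1\cup D_2$, so
\begin{equation}
\label{equation:count}
|\Gamma_1|+|\Gamma_2|\ge\delta-(k_1+k_2)d.
\end{equation}

\emph{Step 1: fixing the auxiliary data.} The tuples $(F,S_1,S_2,D_1,D_2)$ as above form a constructible set, where $D_1$ and $D_2$ are regarded as points of Chow varieties. The numbers $\deg S_i$, $k_i$, $|\Gamma_i|$, $\lambda$ and $|\Sing(X)\cap S_1|$ take finitely many values. So there is an irreducible locally closed family of tuples that dominates $V$ and on which all these numbers are constant. From now on we use these values. This completes the proof of (1).

The pairs $(S_1,S_2)$ depend on $O(\sigma^3)$ parameters. By Theorem~\ref{theorem:Chow} and the bound $k_i\le2\sigma^2$, the curve $D_i$ depends on at most $k_i^2/2+O(\sigma^3)$ parameters. Consider a general fibre of the projection to $(S_1,S_2,D_1,D_2)$. It contains a smooth irreducible locally closed subset $V_1\subset V$, along which $S_1$, $S_2$, $D_1$ and $D_2$ are fixed, such that
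\begin{equation}
\label{equation:slice}
\codim V\ge\codim V_1-\frac{k_1^2+k_2^2}2-O(\sigma^3).
\end{equation}

\emph{Step 2: the tangent space.} Let $F\in V_1$ be general, and let $T\subset R_d$ be the tangent space to $V_1$ at $F$. Every member of $V_1$ contains the fixed schemes $2D_1$ and $2D_2$. Hence all forms in $T$ vanish on them. By Remark~\ref{remark:local}, they also vanish at all nodes of $X$.

Put $t=\deg S_1$. We claim that all forms in $T:S_1$ vanish on $\Lambda$. By generic smoothness, $T\cap S_1R_{d-t}$ is the tangent space to the reduced fibre through $F$ of the map $V_1\to R_d/S_1R_{d-t}$. Let $F'=F+S_1B$ be a point of this fibre close to $F$, and let $p\in\Lambda$.

The number of nodes on $S_1$ is constant on $V_1$, and nodes outside $S_1$ stay outside it under a small deformation. So the node $p'$ of $F'$ close to $p$ lies on $S_1$. Then $p'$ is a singular point of the curve $\{F'=S_1=0\}=X\cap S_1$. This curve is reduced near $p$, so $p$ is an isolated singular point of it. Therefore $p'=p$, and
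$$
0=\nabla F'(p)=B(p)\nabla S_1(p).
$$
Since $S_1$ is smooth at $p$, we get $B(p)=0$. Thus the fibre lies, near $F$, in the affine subspace defined by $B|_\Lambda=0$. This proves the claim.

\emph{Step 3: counting conditions.} The schemes $2D_1\cup\Gamma_1$ and $\Lambda$ lie on $S_1$. The form $S_1$ is not a zero divisor on $2D_2\cup\Gamma_2$, so all forms in $T:S_1^2$ vanish on this scheme. Applying Lemma~\ref{lemma:standard}(1) to $T$ and then to $T:S_1$, we obtain
$$
\codim V_1=\codim T\ge h_{2D_1\cup\Gamma_1}(d)+h_\Lambda(d-t)+h_{2D_2\cup\Gamma_2}(d-2t).
$$
Proposition~\ref{proposition:conditions} applies to each of the three terms, with an empty curve for the second one. It gives $\codim V_1\ge(1-12s/d)N$, where
$$
N=\lambda+\sum_{i=1}^2\big(2k_id-2k_i^2+|\Gamma_i|\big).
$$
We have $N\le10\delta$ and $s\delta/d\le9\sigma^3$. So \eqref{equation:count} yields
$$
\codim V_1\ge N-O(\sigma^3)\ge\delta+\lambda+\sum_{i=1}^2\big(k_id-2k_i^2\big)-O(\sigma^3).
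$$
Combining this with \eqref{equation:slice}, we get (3).
\end{proof}

We can now prove Theorem~\ref{theorem:Severi}. The assumption $1\le\delta\le\frac25d^2-cd^{7/4}$ implies $d^{1/4}>\frac52c$. Choose $c>36C_0$ so large that this forces $d$ to be as large as required above.

By Lemma~\ref{lemma:principal}, it is enough to show that every component of $\V_{d,\delta}$ meets $\V^\circ_{d,\delta}$. Suppose not. By Remark~\ref{remark:local}, there is then an irreducible locally closed subset
$$
V\subset\V_{d,\delta}\setminus\V^\circ_{d,\delta}\quad\text{with}\quad\codim V\le\delta.
$$
Take the least $\delta$ for which such a subset exists. Deleting a separated point from a set that imposes dependent conditions on $R_m$ leaves a set that still imposes dependent conditions. So, by Lemma~\ref{lemma:removal} and the minimality of $\delta$, a general member of $V$ has no separated node.

Apply Proposition~\ref{proposition:estimate}, and put $\varepsilon=cd^{-1/4}<1$. We have
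$$
k_i\le\frac25d-cd^{3/4}+18\sqrt d\le\frac25(1-\varepsilon)d,
$$
so that $g(k_i)\ge\varepsilon k_id$. Since $\delta=d\sigma^2$ and $\sigma^{3/2}\le d^{3/4}$, we conclude that
$$
\codim V-\delta\ge\varepsilon(k_1d+\lambda)-C_0\sigma^3\ge\sigma^{3/2}\Big(\frac c{36}\,d^{3/4}-C_0\sigma^{3/2}\Big)>0.
$$
This contradiction completes the proof of Theorem~\ref{theorem:Severi}.

\section{The proof of Theorem~\ref{theorem:main}}
\label{section:main}

By the previous section, the irreducible set $\V^\circ_{d,\delta}$ is dense in $\V_{d,\delta}$. Order the nodes of its members as in the proof of Lemma~\ref{lemma:principal}. The minimal resolutions $\widetilde X$ then form a smooth projective family over an irreducible base. The locus where $\Pic(\widetilde X)$ is not generated by the plane section and the exceptional curves is a countable union of closed subsets. So it suffices to find one member outside this locus.

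Let $Y$ be the blow up of $\PP^3$ at $\delta$ general points, and put $L=dH-2E$. We saw in the proof of Lemma~\ref{lemma:principal} that $L$ is very ample, and that a general $\widetilde X\in|L|$ is the minimal resolution of a surface $X\in\V^\circ_{d,\delta}$. The divisor
$$
K_Y+L=(-4H+2E)+(dH-2E)=(d-4)H
$$
is globally generated. By Theorem~\ref{theorem:RS}, for a very general $\widetilde X\in|L|$ the group $\Pic(\widetilde X)$ is generated by $H|_{\widetilde X}$ and the conics $E_i\cap\widetilde X$.

The group $\Cl(X)$ is the quotient of $\Pic(\widetilde X)$ by the classes of these conics. Hence a very general member of $\V_{d,\delta}$ is factorial, and Theorem~\ref{theorem:main} follows.

\section{The proof of Theorem~\ref{theorem:sharp}}
\label{section:sharp}

We begin by checking the assertions of Example~\ref{example:plane}.

\begin{lemma}
\label{lemma:example}
Let $1\le a<d/2$. Then $\V_{d,a(d-1)}$ contains an irreducible family of codimension $a(d-1)-\frac a2(5a-2d-5)$.
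\end{lemma}

\begin{proof}
Let $X$ be given by $F=xQ+G^2B$ as in Example~\ref{example:plane}. By Bertini's theorem, $X$ is smooth outside the plane $x=0$. The plane curve $B=0$ is smooth, so the singular points of $X$ are given by $x=G=Q=0$. This is a transversal intersection of $a(d-1)$ points, at which $B\ne0$. At each of them $x$, $G$ and $Q$ are local coordinates, so each is a node.

The form $F$ determines $Q$ and $G^2B$, and the map $(G,B)\mapsto G^2B$ has one-dimensional general fibres. Hence the codimension of the family is
$$
\binom{d+2}2-\binom{a+2}2-\binom{d-2a+2}2+1=2ad-\frac52a^2+\frac32a,
$$
which is the required number.
\end{proof}

\begin{lemma}
\label{lemma:rank}
Suppose that a nodal surface $X$ of degree $d$ carries an effective Weil divisor $D$ with $0<\deg D<d/2$. Then $\Cl(X)$ has rank at least $2$.
\end{lemma}

\begin{proof}
The cokernel of $H^2(\PP^3,\ZZ)\to H^2(X,\ZZ)$ embeds into
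$$
H^3(\PP^3,X;\ZZ)\cong H_3(\PP^3\setminus X,\ZZ).
$$
The last group is torsion free, because a smooth affine threefold has the homotopy type of a three-dimensional CW complex (see \cite{AnFr59}).

The divisor $2D$ is Cartier, since $X$ is nodal. Suppose that $\Cl(X)$ has rank $1$. Then a positive multiple of $2D$ is linearly equivalent to a multiple of the plane section. By the above, the class of $2D$ in $H^2(X,\ZZ)$ is an integral multiple of the class of the plane section. So $d$ divides $2\deg D$, which is impossible.
\end{proof}

Let $C_0$ be the constant of Proposition~\ref{proposition:estimate}. Put
$$
K=2C_0+1,\qquad a=\Big\lceil\frac25d+K\sqrt d\,\Big\rceil,\qquad e=\frac a2(5a-2d-5).
$$
For large $d$ we have $a<d/2$ and $e\ge\frac12Kd^{3/2}>C_0d^{3/2}$.

Let $\delta$ be the least number such that $\V_{d,\delta}$ has a component $V$ with $\codim V\le\delta-e$. By Lemma~\ref{lemma:example}, it exists and satisfies
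$$
1\le\delta\le a(d-1)\le\frac25d^2+(K+1)d^{3/2}.
$$
The closure of $\V^\circ_{d,\delta}$ is a component of codimension $\delta$ by Lemma~\ref{lemma:principal}. Hence $\V_{d,\delta}$ is reducible.

By Lemma~\ref{lemma:removal} and the minimality of $\delta$, a general member of $V$ has no separated node. So Proposition~\ref{proposition:estimate} applies. Since $\sigma^3\le d^{3/2}$, it gives
$$
g(k_1)+g(k_2)\le\codim V-\delta+C_0\sigma^3\le-e+C_0d^{3/2}<0.
$$
Thus $g(k_i)<0$ for some $i$. For this $i$ and large $d$, we get
$$
\frac25d<k_i\le\frac25d+(K+19)\sqrt d<\frac d2.
$$
A general member of $V$ contains a curve of degree $k_i$. Since the Chow variety is projective, every member of $V$ carries an effective Weil divisor of this degree. By Lemma~\ref{lemma:rank}, its class group has rank at least $2$. This proves Theorem~\ref{theorem:sharp} with $c'=K+1$.

Corollary~\ref{corollary:limit} follows from Theorems~\ref{theorem:main}, \ref{theorem:Severi} and \ref{theorem:sharp}, together with the classical case $\delta=0$.

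\end{document}
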